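\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\mbf}[1]{\mathbf{#1}}
\newcommand{\bA}{\mbf{A}}\newcommand{\bB}{\mbf{B}}\newcommand{\bC}{\mbf{C}}
\newcommand{\bD}{\mbf{D}}\newcommand{\bG}{\mbf{G}}\newcommand{\bH}{\mbf{H}}
\newcommand{\bM}{\mbf{M}}\newcommand{\bN}{\mbf{N}}\newcommand{\bP}{\mbf{P}}
\newcommand{\bQ}{\mbf{Q}}\newcommand{\bR}{\mbf{R}}\newcommand{\bS}{\mbf{S}}
\newcommand{\bT}{\mbf{T}}\newcommand{\bU}{\mbf{U}}\newcommand{\bV}{\mbf{V}}
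\newcommand{\bX}{\mbf{X}}\newcommand{\bY}{\mbf{Y}}
\newcommand{\bu}{\mbf{u}}\newcommand{\bv}{\mbf{v}}
\newcommand{\tB}{\widetilde{\bB}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\st}{\mathsf{t}}\newcommand{\sj}{\mathsf{j}}\newcommand{\sJ}{\mathsf{J}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[From diffusion to localization in a random band matrix]{From quantum diffusion to localization in a random band matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how quantum diffusion stops in a one-dimensional random band matrix. For the block Anderson model with $W\times W$ GUE blocks at any fixed disorder, we prove that the mean displacement of a particle at times of order $W^2$ has a scaling limit. At every bulk energy, the limit is a rescaling of the function $e^{-2/\tau}[I_0(2/\tau)+I_1(2/\tau)]$, which passes from $\sqrt{\tau/\pi}$ to a constant. The proof follows the outliers of a scattering matrix and probes them with rank one perturbations.
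\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Motivation}\label{sec:motivation}

A quantum particle in a disordered wire is expected to diffuse for a long time and then to stop. Random band matrices are a standard model in which both stages can be seen. For band width $W$, the prediction is that diffusion lasts until a time of order $W^2$, when the particle has traveled a number of sites of order $W^2$. This picture goes back to Efetov and Larkin for wires \cite{EL83} and to Fyodorov and Mirlin for matrices \cite{FM91}. We work with the following model.

\begin{defn}[Block Anderson model]\label{def:model}
Fix $\sigma>0$. Let $(\bA_k)_{k\in\Z}$ be independent $W\times W$ GUE matrices whose entries have variance $\sigma^2/W$. We define a self-adjoint operator $\bH=\bH_W$ on $\ell^2(\Z)\otimes\C^W$ by
\[
  (\bH f)_k=f_{k-1}+\bA_kf_k+f_{k+1}.
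\]
We write $\bP_k$ for the projection onto the $k$th block, $\bP_-=\sum_{k\le0}\bP_k$, and $\bP_+=1-\bP_-$. For a unit vector $\mbf{e}$ in block $0$ and a real cutoff $\chi\in C_c^\infty(\R)$, the \emph{mean displacement} at time $t$ is
\[
  \cX_W(t)=\sum_{k\in\Z}|k|\,\E\big\|\bP_ke^{-it\bH}\chi(\bH)\mbf{e}\big\|^2.
\]
By unitary invariance, it does not depend on $\mbf{e}$.
\end{defn}

We measure distance in blocks, so the prediction is that $\cX_W(t)$ grows like $\sqrt t$ for $t\ll W^2$ and levels off at order $W$.

Each stage has been studied on its own. Erd\H{o}s and Knowles proved diffusion for band matrices at times $t\ll W^{1/3}$ \cite{EK11}. Yau and Yin \cite{YY25} and Erd\H{o}s and Riabov \cite{ER25} proved it in resolvent form on scales that correspond to $t\le W^{2-\varepsilon}$. Truong, Yang, and Yin obtained the analogous result for block Anderson models with weak hopping \cite{TYY25}. On the localized side, the bounds of \cite{Sch09,PSSS19,CS22,CPSS24} culminated in the work of Drogin, who proved decay on the scale of $W^2$ sites, with a prefactor polynomial in $W$, for a class of real band matrices \cite{Dro25}. Yin recently treated the localization scale of the block Anderson model at arbitrary coupling \cite{Yin26}, and Fan and Zou proved Poisson statistics up to a logarithm from the threshold \cite{FZ26}. At the threshold itself, T.~Shcherbina computed correlations of characteristic polynomials \cite{Shc20}, and Ghosal and Remy study quantum unique ergodicity and its crossover \cite{GR26}.

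To our knowledge, the time evolution on the scale $t\asymp W^2$, where one stage turns into the other, has not been identified for any random band matrix. What is known about it comes from the supersymmetric sigma model and is not rigorous. The closest result of that kind is a closed formula of Khalaf and Ostrovsky for the return probability in a wire \cite{KO17}. In this article, we compute the limit of the mean displacement on this scale.

\subsection{Background}\label{sec:background}

Our approach has parallels in infinitesimal free probability \cite{BS12}. We write $\Tr$ for the trace, $\tr=\frac1W\Tr$, and $\|\cdot\|_1$, $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms.

\begin{defn}[Infinitesimal distribution]
Suppose that the expected spectral distributions of self-adjoint $W\times W$ random matrices $\bT_W$ converge in moments to a probability measure $\pi_0$. The \emph{infinitesimal distribution} of $(\bT_W)$ is the functional on polynomials given by
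\[
  p\mapsto\lim_{W\to\infty}\Big(\E[\Tr p(\bT_W)]-W\int p\,d\pi_0\Big),
\]
provided that the limit exists.
\end{defn}

Because the trace is not normalized, this functional sees individual outliers. Shlyakhtenko used this to explain the outliers of finite-rank perturbations of Gaussian matrices \cite{Shl18}. Au carried the idea over to band matrices \cite{Au21}, and we recall two findings from that work.

\begin{enumerate}[label=(\roman*)]
\item For an $N\times N$ periodically banded GUE matrix of band width $b_N$, the first correction to the unnormalized trace is of order $N/b_N^2$. The infinitesimal distribution therefore has a transition at $N\asymp b_N^2$.
\item Matrices of finite rank are infinitesimally free from the band matrix. More precisely, whatever the rate $b_N\to\infty$, a polynomial in the band matrix that stands between two matrix units may be replaced in the limit by its normalized trace.
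\end{enumerate}

These statements concern polynomials of fixed degree, whereas our times diverge with $W$. Still, both have analogues in our setting. We reveal the blocks $\bA_k$ one at a time and record, in a matrix $0\le\bT\le1$, how much of an incoming wave the revealed part absorbs. On the critical scale, $\Tr\bT$ stays bounded. The limiting spectral distribution of $\bT$ is then $\delta_0$, and all of the information lies in its outliers. As in (ii), a new block acts on these outliers through a normalized trace. As in (i), it changes them only at the next order, and the changes add up to order one after $W$ blocks, that is, after $W^2$ sites.

We also need the limiting density of states. Let $\rho$ be the density of the free convolution of the arcsine law on $[-2,2]$ with the semicircle law of variance $\sigma^2$, and let $m(z)=\int\frac{\rho(E)}{E-z}\,dE$. Biane showed that $m$ extends continuously to the closed upper half-plane \cite{Bia97}. The \emph{bulk} is the open set $\mathcal{B}=\{\rho>0\}$. For $z\in\C^+\cup\mathcal{B}$, subordination takes the form
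\begin{equation}\label{eq:dyson}
  \zeta+\frac1\zeta=-z-\sigma^2m,\qquad m=\zeta+\zeta^2m,
\end{equation}
where $\zeta=\zeta(z)$ is the root of the first equation with $\Im\zeta>0$ and $|\zeta|<1$. For $E\in\mathcal{B}$, we define a length and a time by
\[
  \ell(E)=\frac{4(\Im\zeta(E))^2}{\sigma^2|\zeta(E)|^2},\qquad \st(E)=2\pi\rho(E)\ell(E).
\]

\subsection{Statement of results}\label{sec:results}

Let $I_n$ and $K_n$ denote the modified Bessel functions, and set
\begin{equation}\label{eq:Psi}
  \Psi(\tau)=e^{-2/\tau}\big[I_0(2/\tau)+I_1(2/\tau)\big],\qquad\Psi(0)=0.
\end{equation}

\begin{thm}\label{thm:time}
For any $\sigma>0$ and any real $\chi\in C_c^\infty(\mathcal{B})$,
\[
  \lim_{W\to\infty}\frac{\cX_W(\tau W^2)}{W}=\int2\ell(E)\,\Psi\Big(\frac{\tau}{\st(E)}\Big)\chi(E)^2\rho(E)\,dE,
\]
locally uniformly in $\tau\in[0,\infty)$.
\end{thm}

The function $\Psi$ increases from $\Psi(\tau)\sim\sqrt{\tau/\pi}$ at zero to $\Psi(\infty)=1$. So a particle of energy $E$ first diffuses and then comes to rest at a mean distance of $2\ell(E)W$ blocks. The energy and the disorder only set the units. We are not aware of an earlier appearance of \eqref{eq:Psi} in this role, even at the physical level of rigor.

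We deduce Theorem \ref{thm:time} from a statement at fixed energy. For $z=E+i\eta$ and $a>0$, define
\[
  \Gamma_W(z)=4\eta^2\,\E\big\|\bP_+(\bH-z)^{-1}\bP_-\big\|_2^2,\qquad \Gamma(a)=2aI_1(2\sqrt a)K_1(2\sqrt a).
\]

\begin{thm}\label{thm:resolvent}
Locally uniformly in $(E,b)\in\mathcal{B}\times(0,\infty)$,
\[
  \lim_{W\to\infty}\Gamma_W\Big(E+\frac{ib}{2W^2}\Big)=\Gamma(\st(E)b).
\]
\end{thm}

The same computation gives the frequency spectrum of the current through a bond. Let $\sJ$ be the measure on $\R^2$ defined by
\[
  \sJ(A\times A')=\E\big\|1_A(\bH)[\bH,\bP_-]1_{A'}(\bH)\big\|_2^2.
\]
Let $\sj_W$ be the image of $W^2\chi(E)^2\sJ(dE,dE')$ under $\omega=W^2(E-E')$, symmetrized under $\omega\mapsto-\omega$.

\begin{cor}\label{cor:current}
For $\chi$ as in Theorem \ref{thm:time}, the measures $\sj_W$ converge vaguely to the measure with density
\[
  \frac1{2\pi^2}\int\Re\Gamma(i\st(E)\omega)\,\chi(E)^2\,dE.
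\]
Moreover, $\Re\Gamma(i\omega)\sim\omega^2\log(1/|\omega|)$ as $\omega\to0$.
\end{cor}

The logarithm is what Mott's picture of resonant pairs suggests for a single bond. Mott's law proper concerns the total current and has a different power of the logarithm (see \cite{KLM07}). We do not prove that law.

\begin{rem}\label{rem:scope}
Theorem \ref{thm:time} concerns the first absolute moment, and it takes $W\to\infty$ before $\tau\to\infty$. We do not identify the full law of the displacement, and we do not claim uniformity over all times. The proof uses that the blocks are GUE and that the hopping is deterministic.
\end{rem}

Several ingredients have precedents. The description of a wire by a Brownian motion of its scattering matrix is due to Dorokhov \cite{Dor82} and to Mello, Pereyra, and Kumar \cite{MPK88}, with absorption added in \cite{BPB96}. It was derived rigorously in weak disorder limits in \cite{BD10,BBD12,VV14}. The equation in two variables for a ratio of determinants comes from the sigma model \cite{Rej96,BF96}, and its stationary solution in Bessel functions was found by Skvortsov and Ostrovsky \cite{SO07}. Our way of verifying that solution is modeled on the commuting operator for the Bessel kernel \cite{TW94}. Moving a spectral parameter so as to cancel an It\^o term is the method of characteristics, as in \cite{SW19}. The step that joins these tools to the dynamics is in Section \ref{sec:finite_rank}. There, rank one perturbations reduce the displacement, which is not a function of the eigenvalues of $\bT$, to quantities that are.

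\section{The crossover function}\label{sec:crossover}

We first relate the functions $\Psi$ and $\Gamma$. Differentiating \eqref{eq:Psi} gives $\Psi'(\tau)=\tau^{-1}e^{-2/\tau}I_1(2/\tau)>0$. We recall Macdonald's formula \cite[\S13.7]{Wat44},
\[
  2I_1(\xi)K_1(\xi)=\int_0^\infty e^{-u/2-\xi^2/u}I_1(\xi^2/u)\,\frac{du}{u},\qquad\xi>0.
\]
Taking $\xi=2\sqrt a$ and $u=2a\tau$ and integrating by parts, we obtain
\begin{equation}\label{eq:laplace}
  a\int_0^\infty e^{-a\tau}\Psi(\tau)\,d\tau=\frac{\Gamma(a)}{a}.
\end{equation}
The standard expansions of the Bessel functions give
\begin{equation}\label{eq:expansions}
\begin{aligned}
  \Psi(\tau)&=\sqrt{\tau/\pi}\,\big(1-\tfrac{\tau}{16}+O(\tau^2)\big),&\Gamma(a)&\sim\tfrac12\sqrt a&&(\tau\to0,\ a\to\infty);\\
  \Psi(\tau)&=1-\tfrac1\tau+O(\tau^{-2}),&\Gamma(a)&=a+a^2\log a+O(a^2)&&(\tau\to\infty,\ a\to0).
\end{aligned}
\end{equation}

Both ends can be compared with physical predictions, although the proofs do not use these comparisons. At short times, the contribution of the energy $E$ to $\cX_W(t)$ is $2\sqrt{Dt/\pi}$ with $D=\ell/(2\pi\rho)$. This is the mean displacement of a diffusion with constant $D$. For $E=0$ and $\sigma\to0$, we have $D\sim4/\sigma^2$, the Boltzmann value for velocity $2$ and scattering rate $\sigma^2$. There is no relative correction of order $\sqrt\tau$, as expected without time-reversal symmetry. At long times, the value $2\ell W$ is the first moment of Gogolin's profile \cite{Gog76} with decay length $4\ell W$.

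\section{The mean displacement of a random band matrix}\label{sec:proof}

Section \ref{sec:flow} constructs a flow that reveals the blocks from left to right. Section \ref{sec:freeness} bounds the error terms in this flow, and Section \ref{sec:outliers} derives an equation for the outliers of $\bT$. Section \ref{sec:finite_rank} proves Theorem \ref{thm:resolvent}, and Section \ref{sec:time} returns to the time evolution.

Until Section \ref{sec:time}, we let $(E,b)$ range over a compact subset of $\mathcal{B}\times(0,\infty)$ and put $\eta=b/(2W^2)$, $z=E+i\eta$, $m=m(z)$, and $\zeta=\zeta(z)$. All estimates are uniform in $(E,b)$, and $W$ is large. In particular, $\Im m$ and $\Im\zeta$ are bounded above and below by positive constants. We write $Z=O_*(\beta)$ if $\|Z\|_{L^p}\le C_p\beta$ for every $p<\infty$.

We will use the Combes--Thomas bound. If $\cH$ is block tridiagonal with identity hopping and $-\Im\cH\ge\eta$, then
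\begin{equation}\label{eq:CT}
  \|\bP_j\cH^{-1}\bP_k\|\le2\eta^{-1}e^{-c\eta|j-k|}.
\end{equation}
Indeed, conjugation by the weight $e^{\pm c\eta k}$ changes $\cH$ by at most $\eta/2$ in norm.

\subsection{Revealing one block at a time}\label{sec:flow}

Let $(\bB_x)_{x\in\R}$ be a $W\times W$ Hermitian Brownian motion, normalized so that Wick's formula reads
\begin{equation}\label{eq:wick}
  d\bB\,\bC\,d\bB=\tr(\bC)\,dx,\qquad\Tr(\bC\,d\bB)\Tr(\bC'd\bB)=\tr(\bC\bC')\,dx.
\end{equation}
We call the points $x_k=k\sigma^2$ \emph{junctions} and realize $\bA_k=\bB_{x_k}-\bB_{x_{k-1}}$. For $x\in(x_{k-1},x_k]$, set
\[
  \Sigma_x=\zeta+(x_k-x)m,\qquad y=\Im\Sigma_x\asymp1.
\]
Let $\cH_x$ be the restriction of $\bH-z$ to the blocks $j\le k$, with $\bA_k$ replaced by $\bB_x-\bB_{x_{k-1}}-\Sigma_x$. The scalar $\Sigma_x$ stands in for everything that has not yet been revealed. This process is stationary under shifts of $x$ by $\sigma^2$.

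We also allow a \emph{perturbed} flow, in which $\cH_x$ is replaced by $\cH_x-2i\eta\bV$ for $x\ge0$. Here $\bV=\bP_-\bV\bP_-$ has rank at most one, satisfies $\|\bV\|\le\frac14$, and is a measurable function of $(\bA_k)_{k\le0}$. In either case,
\[
  -\Im\cH_x=\mbf{\Lambda}+y\bP_k,\qquad\mbf{\Lambda}=\eta(1+\bV+\bV^*)\ge\eta/2.
\]
Let $\cG=\cH_x^{-1}$, and let $\bG$ be its last diagonal block. We identify the range of $\bP_k$ with $\C^W$. The identities $\Im\cG=\cG^*(\mbf{\Lambda}+y\bP_k)\cG=\cG(\mbf{\Lambda}+y\bP_k)\cG^*$ say that the scattering matrix
\[
  \begin{pmatrix}\bR&\bY\\ \bX&\bS\end{pmatrix}
  =1+2i\begin{pmatrix}\mbf{\Lambda}^{1/2}\cG\mbf{\Lambda}^{1/2}&\sqrt y\,\mbf{\Lambda}^{1/2}\cG\bP_k\\ \sqrt y\,\bP_k\cG\mbf{\Lambda}^{1/2}&y\bG\end{pmatrix}
\]
is unitary. In particular,
\begin{equation}\label{eq:unitary}
\begin{gathered}
  \bT:=\bX^*\bX=1-\bR^*\bR,\qquad\bX\bX^*=1-\bS\bS^*,\qquad\bR^*\bY=-\bX^*\bS,\\
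  \bY^*\bY=1-\bS^*\bS=4y(\Im\bG-y\bG^*\bG).
\end{gathered}
\end{equation}
The matrix $\bG$ is the inverse of a Schur complement, so $\bX\bX^*\ge2\eta y\bG\bG^*>0$. Thus $\bT$ has exactly $W$ nonzero eigenvalues $1\ge T_1\ge\dots\ge T_W>0$, which it shares with $1-\bS^*\bS$. We write
\begin{equation}\label{eq:svd}
  \bS=\sum_i\sqrt{1-T_i}\,\mbf{p}_i\mbf{q}_i^*,\qquad\bu_i=T_i^{-1/2}\bX^*\mbf{p}_i,\qquad\bv_i=T_i^{-1/2}\bY\mbf{q}_i
\end{equation}
for a singular value decomposition of $\bS$ and the associated orthonormal families. Unitarity gives $\bR\bu_i=-\sqrt{1-T_i}\,\bv_i$.

The quantities that we follow are
\begin{gather*}
  g=\Tr\bT,\qquad\bD=\bY\bX,\qquad\delta=\tr\bG-m,\\
  \theta=-2iyW\delta,\qquad\alpha=\tr(\bG^2)-\frac{\Im m}{y}.
\end{gather*}
Note that $\|\bG\|\le1/y$, so $|\alpha|\le C$ and $|\theta|\le CW$. We introduce a slow clock $s$ by $ds=dx/(4y^2W)$ and $s(0)=0$. One block takes the time $1/L$ on this clock, where
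\[
  L=\frac{4W}{\sigma^2}\Im\zeta\,\Im(\zeta+\sigma^2m)=(\ell(E)+o(1))W.
\]
We also set $a=4\eta WL\Im m$, so that $a=\st(E)b+o(1)$.

\begin{lemma}\label{lem:flow}
Let $d\tB=d\bB-\delta\,dx$ and $d\bM=\frac i{2y}\bY\,d\bB\,\bX$. Between junctions,
\begin{align}
  d\bR&=\tfrac i{2y}\bY\,d\tB\,\bX=d\bM+\theta\bD\,ds,\label{eq:dR}\\
  d\theta&=\alpha\theta\,dx+2iy\Tr(\bG^2d\bB),\label{eq:dtheta}\\
  d\bD&=\alpha\bD\,dx-\bY(\bG\,d\tB+d\tB\,\bG)\bX.\label{eq:dD}
\end{align}
Let a subscript $+$ denote the value just after a junction $x_k$. With $\omega_0=\zeta/|\zeta|$ and $\kappa=1-\eta|\zeta|^2/\Im\zeta$, we have
\begin{equation}\label{eq:jump}
  \bS_+=\kappa\omega_0^2\bS+1-\kappa,\qquad\theta_+=\kappa\omega_0^2\theta.
\end{equation}
If $k\ge0$, then $\bP_-\bR\bP_-$ does not jump, while $\bX\bP_-$ and $\bP_-\bY$ are multiplied by $-\sqrt\kappa\,\omega_0$. Finally, $\mbf{\Delta}=\bS^*\bS-\bS_+^*\bS_+$ satisfies
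\begin{equation}\label{eq:Delta}
  \|\mbf{\Delta}\|\le CW^{-2},\qquad\Tr\mbf{\Delta}=\frac aL+O\Big(\frac{1+g+|\theta|}{W^2}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The last diagonal block of $\cH_x$ has differential $d\bB+m\,dx$. By It\^o's formula and \eqref{eq:wick}, $d\cG=-\cG\bP_k\,d\tB\,\bP_k\cG$. This gives \eqref{eq:dR}. Since $dy=-\Im m\,dx$, it also gives \eqref{eq:dtheta} and
\[
  d\bX=-\Big(\bG\,d\tB+\frac{\Im m}{2y}dx\Big)\bX,\qquad d\bY=-\bY\Big(d\tB\,\bG+\frac{\Im m}{2y}dx\Big).
\]
The product rule now yields \eqref{eq:dD}, because
\begin{equation}\label{eq:contraction}
  d\bY\,d\bX=\bY\,d\bB\,\bG^2d\bB\,\bX=\tr(\bG^2)\,\bY\bX\,dx.
\end{equation}

Just after $x_k$, the new diagonal block is $-z-\zeta-\sigma^2m=1/\zeta$ by \eqref{eq:dyson}. Taking the Schur complement of this block returns $\cH_{x_k}$. So the old blocks of $\cG$ do not change, and for $j\le k$,
\[
  (\cG_+)_{k+1,j}=-\zeta\cG_{k,j},\qquad(\cG_+)_{j,k+1}=-\zeta\cG_{j,k},\qquad\bG_+=\zeta+\zeta^2\bG.
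\]
By \eqref{eq:dyson}, $\delta_+=\zeta^2\delta$ and $y_+=\Im(-1/\zeta)-\eta=\kappa y/|\zeta|^2$. Hence $2iy_+\zeta=\kappa(\omega_0^2-1)$, and the rules for the jumps follow. The first bound in \eqref{eq:Delta} follows from \eqref{eq:jump}. For the second, $\Tr\mbf{\Delta}=g_+-g$ and
\[
  g_+=\|\bX_+\|_2^2=\kappa g+4\eta y_+\|\bG_+\|_2^2=\kappa g+4\eta W\Im(m+\delta_+)-\frac{\eta g_+}{y_+},
\]
where the last step uses \eqref{eq:unitary}.
\end{proof}

For later use, \eqref{eq:wick} gives the following rules for any bounded operator $\bC$:
\begin{equation}\label{eq:cov}
\begin{gathered}
  d\bM^*\bC\,d\bM=\Tr(\bY^*\bC\bY)\bT\,ds,\qquad|\Tr(\bC\,d\bM)|^2=\|\bX\bC\bY\|_2^2\,ds,\\
  d\bM\,\bC\,d\bM=-\Tr(\bC\bD)\bD\,ds,\qquad[\Tr(\bC\,d\bM)]^2=-\Tr(\bC\bD\bC\bD)\,ds.
\end{gathered}
\end{equation}

\subsection{Error terms along the band}\label{sec:freeness}

Every term in \eqref{eq:dR} and \eqref{eq:cov} that we would like to discard contains $\bD$. The identity \eqref{eq:contraction} resembles infinitesimal freeness: between the two factors $\bY$ and $\bX$, which are effectively of finite rank, the new block contributes only a normalized trace. This is why the drift in \eqref{eq:dD} is essentially a scalar multiple of $\bD$. The scalar turns out to have negative real part. Indeed, by \eqref{eq:unitary} and the Cauchy--Schwarz inequality,
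\[
  \Re\tr(\bG^2)=\tr(\bG^*\bG)-2\tr[(\Im\bG)^2]\le\frac{\Im\tr\bG}{y}-2(\Im\tr\bG)^2.
\]
So there is a constant $c_0>0$ such that
\begin{equation}\label{eq:damping}
  \Re\alpha\le-c_0\quad\text{whenever}\quad|\theta|\le c_0W.
\end{equation}

Let $\psi=\Tr(\bR^*\bD)$. For the unperturbed flow and $x\ge0$, we need a few more quantities. Given a projection $\bP\le\bP_-$ that depends only on $(\bA_k)_{k\le0}$, set
\begin{gather*}
  w_\bP=\|\bX\bP\|_2^2,\qquad\tilde w_\bP=\|\bP\bY\|_2^2,\\
  \psi_\bP=\Tr(\bP\bR^*\bD),\qquad\psi'=\Tr(\bP_-\bR^*\bP_-\bD).
\end{gather*}
We abbreviate $w=w_{\bP_-}$ and $\tilde w=\tilde w_{\bP_-}$. Transposing $\bB$ preserves its law and exchanges $\bX$ with $\bY^{\mathsf T}$. So every estimate for $w_\bP$ has a counterpart for $\tilde w_\bP$. By \eqref{eq:unitary}, \eqref{eq:dR}, and \eqref{eq:cov}, we have $\psi_\bP=-\Tr(\bP\bX^*\bS\bX)$ and
\begin{equation}\label{eq:dw}
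  dw_\bP=-\big(gw_\bP+2\Re(\theta\psi_\bP)\big)ds+dM,\qquad d\langle M\rangle\le4w_\bP^2\,ds,\qquad|\psi_\bP|\le w_\bP.
\end{equation}
Here and below, $M$ denotes a martingale that may change from line to line. At a junction, $w_\bP$ is multiplied by $\kappa<1$. Between junctions, \eqref{eq:dw} also holds with $(g,\psi)$ in place of $(w_\bP,\psi_\bP)$. Since $\bX\bP$ solves a linear equation, $w_\bP$ vanishes either always or never. In the first case, we interpret $\psi_\bP/w_\bP$ as zero.

\begin{prop}\label{prop:apriori}
Uniformly in $x\ge0$ and in the perturbation,
\[
  \theta,\ g=O_*(1),\qquad\|\bD\|_2,\ \psi=O_*(e^{-cx}+W^{-1/2}).
\]
For the unperturbed flow, $\psi'$ and $\psi_\bP/w_\bP$ are also $O_*(e^{-cx}+W^{-1/2})$, uniformly in $\bP$.
\end{prop}

\begin{proof}
The perturbation changes $\bS$ by a matrix of rank at most one and norm at most two. It therefore changes $\theta=2iyWm-\Tr(\bS-1)$ and $g=W-\|\bS\|_2^2$ by a bounded amount. So it suffices to bound these two quantities for the unperturbed flow.

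We begin with $\theta$ at a given point $x$. Delete all blocks that lie more than $W^3$ blocks to the left, and subtract $\zeta$ from the first remaining diagonal block. By \eqref{eq:CT} and the resolvent identity, this changes $\theta_x$ by $O(1)$. The truncated flow still satisfies \eqref{eq:dtheta}, \eqref{eq:jump}, and \eqref{eq:damping}. It starts from $\bG=(1/\zeta-\zeta)^{-1}=m$, that is, from $\theta=0$. Stop it when $|\theta|$ reaches $c_0W$. The noise in \eqref{eq:dtheta} has a bounded rate of quadratic variation. So, for a small constant $c_1>0$, the drift of $\mathcal{V}=e^{c_1|\theta|^2}$ before the stopping time is at most
\[
  c_1\mathcal{V}(C-c_0|\theta|^2)\le C'-\mathcal{V}.
\]
The jumps only decrease $\mathcal{V}$. It follows that the probability of stopping before $x$ is at most $CW^3e^{-c_1c_0^2W^2}$, and that $\E[\mathcal{V}_x;\text{no stop}]\le C$. Since $|\theta|\le CW$, we conclude that $\theta=O_*(1)$.

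Next, \eqref{eq:dw} and Young's inequality give, for any $A>0$ and $p\ge2$,
\[
  \frac d{ds}\E g^p\le\E\big[-pg^{p+1}+2p(|\theta|+p)g^p\big]\le C_{A,p}-A\,\E g^p.
\]
By \eqref{eq:Delta}, a junction adds at most $C_p(1+\E g^p)/W$. For $A$ large, we obtain $\E g_{x_{k+1}}^p\le(1-c/W)\E g_{x_k}^p+C/W$. Stationarity then bounds $\E g^p$ at the junctions, and hence everywhere.

Now let $Z$ be one of $\bD$, $\psi$, $\psi'$, and $\psi_\bP/w_\bP$, with $|\bD|$ standing for $\|\bD\|_2$. In each case, $|Z|\le1+g$. We claim that between junctions,
\begin{equation}\label{eq:Z}
  dZ=\alpha Z\,dx+f\,dx+dM,\qquad|f|+\Big(\frac{d\langle M\rangle}{dx}\Big)^{1/2}\le\Upsilon:=\frac{C(1+g+|\theta|)^2}{\sqrt W},
\end{equation}
where $\langle M\rangle$ is the total quadratic variation. For $\bD$, this follows from \eqref{eq:dD} and $\|\bX\|_2^2=\|\bY\|_2^2=g$. For the traces, let $\bP$ and $\bQ$ be projections. By \eqref{eq:dR} and \eqref{eq:dD},
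\begin{align*}
  d\Tr(\bP\bR^*\bQ\bD)={}&\alpha\Tr(\bP\bR^*\bQ\bD)\,dx-\Tr\big[\bP\bR^*\bQ\bY(\bG\,d\tB+d\tB\,\bG)\bX\big]\\
  &-\tfrac i{2y}\Tr\big[\bP\bX^*d\tB^*\,\bY^*\bQ\bY\bX\big]\\
  &+\tfrac i{2y}\big[\tr(\bY^*\bQ\bY\bG)\Tr(\bP\bT)+\tr(\bY^*\bQ\bY)\Tr(\bP\bX^*\bG\bX)\big]dx.
\end{align*}
Suppose that $\|\bX\bP\|_2^2$ and $\|\bP\bR^*\bQ\bY\|_2^2$ are both at most $\beta$. Then the terms after the first have drift $O(\beta(g+|\theta|)/W)$ and quadratic variation $O(\beta^2/W)\,dx$. We can always take $\beta=g$, which proves \eqref{eq:Z} for $\psi$ and $\psi'$. If $\bQ=1$, then \eqref{eq:unitary} allows $\beta=w_\bP$. Together with \eqref{eq:dw} and It\^o's formula for a quotient, this proves \eqref{eq:Z} for $\psi_\bP/w_\bP$.

At a junction, $|Z|$ increases by at most $CW^{-1/2}$. For $\psi'$ and $\psi_\bP/w_\bP$, this is immediate from Lemma \ref{lem:flow}. For the other two, we write
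\[
  \|\bD\|_2^2=\Tr[(1-\bS^*\bS)(1-\bS\bS^*)],\qquad\psi=-\Tr[\bS(1-\bS\bS^*)],
\]
and use that $\|\bS_+-\omega_0^2\bS\|_1\le C/W$.

Finally, \eqref{eq:Z} gives, for integers $p\ge1$,
\[
  \frac d{dx}\E|Z|^{2p}\le\E\big[2p\Re\alpha\,|Z|^{2p}+2p|Z|^{2p-1}\Upsilon+2p^2|Z|^{2p-2}\Upsilon^2\big]\le-c_0\E|Z|^{2p}+\frac{C_p}{W^p}.
\]
Here we used Young's inequality, the bound $\Upsilon=O_*(W^{-1/2})$, and \eqref{eq:damping}. The event $|\theta|>c_0W$ is harmless because its probability is smaller than any power of $1/W$. So each block multiplies $\|Z\|_{L^{2p}}$ by a constant less than one and adds $O(W^{-1/2})$. The proposition follows. (The constant $c$ in the exponent may depend on $p$, which does not matter below.)
\end{proof}

\subsection{An equation for the outliers}\label{sec:outliers}

We encode the eigenvalues of $\bT$ in a function on $\Omega=[-1,0]\times[0,\infty)$. For $(\lambda,\mu)\in\Omega$, let
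\[
  F(\lambda)=\Tr\log(1+\lambda\bT),\qquad\Phi=\frac{\det(1+\lambda\bT)}{\det(1+\mu\bT)}\in[0,1],\qquad h=\frac{\Phi-1}{\mu-\lambda}.
\]
The rational function $h$ is smooth on $\Omega$, and $h(0,0)=-g$. In computations we assume that $\lambda>-1$ and extend by continuity. We put
\[
  \bQ_\lambda=\lambda(1+\lambda\bT)^{-1},\qquad\bU=(1+\lambda\bT)^{-1}(1+\mu\bT)^{-1},
\]
so that $\bQ_\mu-\bQ_\lambda=(\mu-\lambda)\bU$. Since $\Phi\le1+\lambda T_i$ and $1-T_i\le1+\lambda T_i$ for every $i$,
\begin{equation}\label{eq:Ubounds}
  \|\Phi\bU\|\le1,\qquad\|\Phi(\bU-1)\|_1\le(1+\mu)g,\qquad\sqrt\Phi\,\|(1+\lambda\bT)^{-1}\bR^*\|\le1.
\end{equation}
The derivative of $h$ with respect to $\bT$ in a direction $\mbf{\Delta}$ is $-\Phi\Tr(\bU\mbf{\Delta})$. In particular, $h$ is $1$-Lipschitz for the trace norm on matrices $0\le\bT\le1$, and $|h|\le g$.

We may also regard $h$ as a function of a contraction $\bC$ through $\bT=1-\bC^*\bC$. Let $\bC=\operatorname{diag}(\sqrt{1-T_i})$, let $\mbf{E}^{(i,j)}$ be a matrix unit, and define
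\[
  h_{ij}=\partial_\epsilon\partial_{\bar\epsilon}\,h(\bC+\epsilon\mbf{E}^{(i,j)})\big|_{\epsilon=0},\qquad\cL=\partial_\mu\,\mu(1+\mu)\partial_\mu-\partial_\lambda\,\lambda(1+\lambda)\partial_\lambda.
\]

\begin{lemma}\label{lem:laplacian}
We have $0\le h_{ij}\le2(1+\mu)$ and $\sum_{i,j}T_iT_jh_{ij}=\cL h$.
\end{lemma}

\begin{proof}
Differentiating $F(\lambda)=\log\det(1+\lambda-\lambda\bC^*\bC)$ gives
\begin{equation}\label{eq:Fij}
  \partial_\epsilon F(\lambda)=-\delta_{ij}\frac{\lambda\sqrt{1-T_i}}{1+\lambda T_i},\qquad\partial_\epsilon\partial_{\bar\epsilon}F(\lambda)=-\frac{\lambda(1+\lambda)}{(1+\lambda T_i)(1+\lambda T_j)}.
\end{equation}
Writing $U_i$ for the eigenvalue of $\bU$ that corresponds to $T_i$, we obtain
\begin{multline*}
  (\mu-\lambda)h_{ij}=\Phi\Big[\frac{\mu(1+\mu)}{(1+\mu T_i)(1+\mu T_j)}-\frac{\lambda(1+\lambda)}{(1+\lambda T_i)(1+\lambda T_j)}\\+\delta_{ij}(\mu-\lambda)^2(1-T_i)U_i^2\Big].
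\end{multline*}
After multiplication by $\Phi$, the three terms lie between zero and $\mu(1+\mu)$, $-\lambda$, and $(\mu-\lambda)^2$ respectively. This proves the bound.

A direct calculation shows that $\cL(\mu-\lambda)^{-1}=0$ away from the origin. With $H(\lambda)=\lambda(1+\lambda)F'(\lambda)$, the product rule then gives
\begin{multline*}
  (\mu-\lambda)\cL h=\Phi\Big[\mu(1+\mu)F'(\mu)^2-\lambda(1+\lambda)F'(\lambda)^2\\+2\frac{H(\mu)-H(\lambda)}{\mu-\lambda}-H'(\mu)-H'(\lambda)\Big].
\end{multline*}
Up to an affine function, $H(\lambda)=\sum_i\frac{1-T_i}{T_i(1+\lambda T_i)}$. So the second line equals $(\mu-\lambda)^2\sum_iT_i^2(1-T_i)U_i^2$. Comparing the two displays proves the identity.
\end{proof}

We write $\langle\varphi,f\rangle=\iint_\Omega\varphi f\,d\lambda\,d\mu$. We call a deterministic function $\varphi$ \emph{admissible} if $\langle|\varphi|,(1+\mu)^p\rangle\le C_p$ for every $p$.

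\begin{prop}\label{prop:equation}
Let $\varphi$ be admissible. Uniformly in $x\ge0$ and in the perturbation,
\[
  \langle\varphi,h_x-h_0\rangle=\int_0^x\langle\varphi,\cL h-a\Phi\rangle\,ds+M_x+O_*\big((1+s)W^{-1/2}\big),
\]
where $s=s(x)$ and $M$ is a martingale with $M_x=O_*(\sqrt s)$. Moreover, $\langle\varphi,h_x-h_{x'}\rangle=O_*(W^{-1/2})$ if $x,x'\ge0$ and $|x-x'|\le\sigma^2$.
\end{prop}

\begin{proof}
Between junctions, we apply It\^o's formula to $h$ as a function of $\bR$. By \eqref{eq:wick}, the mixed second derivatives contribute
\[
  \sum_{i,j}\partial_\epsilon\partial_{\bar\epsilon}\,h(\bR+\epsilon\bY\mbf{q}_i\mbf{p}_j^*\bX)\big|_{\epsilon=0}\,ds.
\]
Since $\bY\mbf{q}_i\m{}\mbf{p}_j^*\bX=\sqrt{T_iT_j}\,\bv_i\bu_j^*$, this equals $\cL h\,ds$ by \eqref{eq:svd} and Lemma \ref{lem:laplacian}. The first two holomorphic derivatives of $h$ in a direction $\mbf{E}$ are
\begin{gather*}
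  \partial h[\mbf{E}]=\Phi\Tr(\bU\bR^*\mbf{E}),\\
  \partial^2h[\mbf{E},\mbf{E}]=\Phi\Big[(\mu-\lambda)[\Tr(\bU\bR^*\mbf{E})]^2+\Tr\big(\bU\bR^*\mbf{E}(\bQ_\lambda+\bQ_\mu)\bR^*\mbf{E}\big)\Big].
\end{gather*}
Put $\bN=\bR^*\bD$. By \eqref{eq:dR} and \eqref{eq:cov},
\[
  dh=(\cL h+\mathcal{E})\,ds+2\Re\big[\Phi\Tr(\bU\bR^*d\bM)\big],
\]
where
\[
  \mathcal{E}=\Phi\Re\Big[2\theta\Tr(\bU\bN)-(\mu-\lambda)\Tr(\bU\bN\bU\bN)-\Tr(\bU\bN)\Tr((\bQ_\lambda+\bQ_\mu)\bN)\Big].
\]
By \eqref{eq:Ubounds}, the martingale term has quadratic variation at most $4g\,ds$.

Each of $\bU$, $\bQ_\lambda$, and $\bQ_\mu$ is a scalar of size at most $1+\mu$ plus a remainder $\bC$. By \eqref{eq:Ubounds}, the remainder satisfies $\sqrt\Phi\,\|\bC\bR^*\|_2\le(1+\mu)^2\sqrt g$. With $\varepsilon=|\psi|+\sqrt g\,\|\bD\|_2$, we conclude that
\[
  |\mathcal{E}|\le C(1+\mu)^4\big(|\theta|\varepsilon+\varepsilon^2+\|\bD\|_2^2\big)=O_*\big((1+\mu)^4(e^{-cx}+W^{-1/2})\big),
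\]
where we used Proposition \ref{prop:apriori}. The integral of $e^{-cx}$ against $ds$ is $O(1/W)$.

At a junction, we compute $h$ from $1-\bS^*\bS$ and interpolate linearly. By \eqref{eq:Delta} and \eqref{eq:Ubounds},
\[
  h_+-h=-\Phi\Tr\mbf{\Delta}+O_*\Big(\frac{1+\mu}{W^2}\Big)=-\frac aL\Phi+O_*\Big(\frac{1+\mu}{W^2}\Big).
\]
Since $|\cL h|\le2(1+\mu)g^2$, these estimates and the Burkholder--Davis--Gundy inequality prove the second assertion. We apply that assertion to the admissible function $(\mu-\lambda)\varphi$. It shows that $\langle\varphi,\Phi\rangle$ varies by $O_*(W^{-1/2})$ over a block. So we may replace the sum over the junctions by $-a\int\langle\varphi,\Phi\rangle\,ds$, and the first assertion follows.
\end{proof}

Since $\Phi=1+(\mu-\lambda)h$, the drift in Proposition \ref{prop:equation} is $\cL_ah-a$, where $\cL_a=\cL-a(\mu-\lambda)$. We only need to test it against two functions. For $r>0$, let
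\[
  e_r=2I_0\big(2\sqrt{r(1+\lambda)}\big)K_0\big(2\sqrt{r(1+\mu)}\big),\qquad\cK=\int_a^\infty e_r\,dr.
\]

\begin{lemma}\label{lem:green}
The positive functions $e_a$ and $\cK$ are admissible, and $a^2\langle e_a,1\rangle=\Gamma(a)$. Moreover,
\[
  \langle\cK,\cL_ah\rangle=-h(0,0),\qquad\langle e_a,\cL_ah\rangle=-\langle(\mu-\lambda)\cK,h\rangle.
\]
\end{lemma}

\begin{proof}
Put $\xi=2\sqrt{r(1+\lambda)}$ and $\xi'=2\sqrt{r(1+\mu)}$, and define
\[
  p_r=r\big[\xi I_1(\xi)K_0(\xi')+\xi'K_1(\xi')I_0(\xi)\big]>0.
\]
We use the antiderivatives $\int\xi^nI_{n-1}=\xi^nI_n$ and $\int\xi^nK_{n-1}=-\xi^nK_n$ and the Wronskian identity. They give
\[
  \langle e_r,1\rangle=\frac2r(I_1K_1)(2\sqrt r)=O(r^{-3/2}),\qquad\langle p_r,1\rangle=2\sqrt r\,(I_2K_1+I_1K_2)(2\sqrt r)=1.
\]
For $r\ge a$, both $e_r$ and $p_r$ are bounded by $C[r(1+\mu)]^Ce^{-(\xi'-\xi)}$. This proves admissibility. It also shows that $\langle p_r,h\rangle\to h(0,0)$ as $r\to\infty$.

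Let $f(r,u)$ be either $I_0(2\sqrt{ru})$ or $K_0(2\sqrt{ru})$. Bessel's equation gives $\partial_uu\partial_uf=rf$ and $\partial_rr\partial_rf=uf$. Since $f$ depends only on $ru$, we also have $\partial_uu^2\partial_uf=\partial_rr^2\partial_rf$. Thus,
\[
  \big(\partial_uu(u-1)\partial_u-au\big)f=\big(\partial_rr(r-a)\partial_r-r\big)f.
\]
Applying this with $u=1+\mu$ and with $u=1+\lambda$, we find that
\[
  \cL_ae_r=-\partial_r\big[(1-a/r)p_r\big].
\]
Integration by parts on $\Omega$ produces no boundary terms, because the coefficients of $\cL$ vanish on the relevant sides and $e_r$ decays rapidly in $\mu$. Therefore,
\[
  \int_a^R\langle e_r,\cL_ah\rangle\,dr=-(1-a/R)\langle p_R,h\rangle\to-h(0,0)\qquad\text{as }R\to\infty.
\]
This is the first identity. It holds for every $a>0$, and its derivative in $a$ is the second.
\end{proof}

Define $\mathcal{U}=\langle\cK,h\rangle$ and $\bar g=a\langle\cK,1\rangle\asymp1$. Testing Proposition \ref{prop:equation} against $\cK$ gives
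\begin{equation}\label{eq:U}
  \mathcal{U}_x-\mathcal{U}_0=\int_0^x(g-\bar g)\,ds+M_x+O_*\big((1+s)W^{-1/2}\big),
\end{equation}
for the perturbed flow as well as the unperturbed one. We draw three more consequences for the unperturbed flow. By stationarity, the terms $e^{-cx}$ in the bounds for $\bD$ and $\psi$ may be dropped in this case.

\begin{cor}\label{cor:stationary}
For the unperturbed flow, the following hold.
\begin{enumerate}[label=(\roman*)]
\item At $x=0$, we have $\E[g-\langle\cK,\cL h\rangle]=\Gamma(a)+O(W^{-1/2})$.
\item At $x=0$, the tail $t_J=\sum_{i>J}T_i$ satisfies $\lim_{J\to\infty}\limsup_{W\to\infty}\E t_J=0$.
\item For all $x\ge0$, we have $\|w\|_{L^2}+\|\tilde w\|_{L^2}\le C(1+s)^{-2}$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) Let $\mathcal{Q}=\langle(\mu-\lambda)\cK,h\rangle$. By Lemma \ref{lem:green}, $g-\langle\cK,\cL h\rangle=-a\mathcal{Q}$, and the drift of $\langle e_a,h\rangle$ is $-\mathcal{Q}-\Gamma(a)/a$. We take expectations in Proposition \ref{prop:equation} at a junction with $s\asymp1$, where the left-hand side vanishes by stationarity. The function $x\mapsto\E\mathcal{Q}_x$ is periodic and varies by $O(W^{-1/2})$. Hence $-a\E\mathcal{Q}_0=\Gamma(a)+O(W^{-1/2})$.

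(ii) Fix $\mu_0\ge1$, and let $0<\mu\le\mu_0$. We repeat the computation of Proposition \ref{prop:equation} for $F(\mu)$. By \eqref{eq:Fij}, its drift on the slow clock is
\[
  -\mu(1+\mu)F'(\mu)^2+\Re\big([\Tr(\bQ_\mu\bN)]^2-2\theta\Tr(\bQ_\mu\bN)\big).
\]
The second term is $O_*(\mu W^{-1/2})$, with a constant that depends on $\mu_0$. By concavity and \eqref{eq:Delta}, the jump at a junction is at most $\mu a/L+O_*(\mu W^{-2})$. Stationarity then shows that the average of $(1+\mu)\E F'(\mu)^2$ over a block is at most $a+o(1)$. Integrating in $\mu$, the average of $\E F(\mu_0)$ is at most $2\sqrt{a(1+\mu_0)}+o(1)$. The same bound holds at $x=0$, since $\E F(\mu_0)$ varies by $O(1/W)$ over a block.

We have $T_i\le g/J$ for $i>J$, and $\log(1+u)\ge u-u^2$ for $u\ge0$. Hence
\[
  t_J\le\frac{F(\mu_0)}{\mu_0}+\frac{\mu_0g^2}{J}.
\]
Taking $\mu_0=\sqrt J$ proves (ii).

(iii) By \eqref{eq:dw},
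\[
  \log\frac{w_x}{w_0}\le-\int_0^xg\,ds+2\int_0^x\frac{|\theta\psi_{\bP_-}|}{w}\,ds+M_x,\qquad\langle M\rangle_x\le4s.
\]
We have $|\mathcal{U}|\le Cg$. So \eqref{eq:U} and Proposition \ref{prop:apriori} show that, for $s\ge1$, the right-hand side equals $-\bar gs+O_*(\sqrt s+sW^{-1/2})$. If $s\le W^2$, then this error is $O_*(s^{3/4})$. The probability that $w_x>w_0e^{-\bar gs/2}$ therefore decays faster than any power of $s$. Since $w\le g=O_*(1)$, this proves (iii) for $s\le W^2$. If $s>W^2$, then the last block $k$ satisfies $\eta k\ge cs/W\ge c\sqrt s$, and \eqref{eq:CT} gives $w\le Cs^Ce^{-c\sqrt s}$.
\end{proof}

\subsection{Finite-rank perturbations}\label{sec:finite_rank}

We now prove Theorem \ref{thm:resolvent}. In this section, we index the flow by $s$. Quantities without a superscript refer to the unperturbed flow. We fix the horizon $S=W^{1/8}$.

\begin{lemma}\label{lem:flux}
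We have $\Gamma_W(z)=\E g_0-\int_0^S\E[w\tilde w]\,ds+o(1)$.
\end{lemma}

\begin{proof}
Consider
\[
  \gamma=\Tr(\bP_--\bP_-\bR^*\bP_-\bR\bP_-)=\|\bP_+\bR\bP_-\|_2^2+w.
\]
This process starts at $g_0$ and does not jump. By \eqref{eq:CT}, it converges boundedly along the junctions to $4\eta^2\|\bP_+(\bH-z)^{-1}\bP_-\|_2^2$. By \eqref{eq:dR} and \eqref{eq:cov}, its drift is $-w\tilde w-2\Re(\theta\psi')$. Thus,
\[
  \Gamma_W(z)=\E g_0-\int_0^\infty\E\big[w\tilde w+2\Re(\theta\psi')\big]\,ds.
\]
On $[0,S]$, the term with $\psi'$ contributes $O(SW^{-1/2})$ by Proposition \ref{prop:apriori}. Since $|\psi'|\le\sqrt{w\tilde w}$, the integral over $[S,\infty)$ is $O(1/S)$ by Corollary \ref{cor:stationary}(iii).
\end{proof}

The product $w\tilde w$ depends on where the wave is absorbed, so Proposition \ref{prop:equation} does not apply to it directly. We recover it as the response of $g$ to rank one perturbations. Let $\bu_i$, $\bv_j$, $T_i$, and $h_{ij}$ denote the values at $x=0$, with the decomposition \eqref{eq:svd} chosen measurably. Put
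\[
  w_i=\|\bX\bu_i\|^2,\qquad\tilde w_j=\|\bY^*\bv_j\|^2.
\]

\begin{lemma}\label{lem:rank_one}
For any fixed $i$ and $j$,
\[
  \int_0^S\E[w_i\tilde w_j]\,ds=\E\big[T_iT_j\langle\cK,h_{ij}\rangle\big]+O(W^{-1/8}).
\]
\end{lemma}

\begin{proof}
Take $\bV=\epsilon\bu_i\bv_j^*$ with $|\epsilon|=W^{-1/8}$. We mark the perturbed flow with a superscript $\epsilon$, and we write $\oint$ for the average over the phase of $\epsilon$. The resolvent identity gives, for all $s\ge0$,
\begin{equation}\label{eq:rank_one}
  \bS^\epsilon=\bS+\epsilon'\,\bX\bu_i\bv_j^*\bY,\qquad\epsilon'=\frac{\epsilon}{1-\epsilon\,\bv_j^*(\bR-1)\bu_i}.
\end{equation}
Since $\|\bR-1\|\le2$, we have $\oint\epsilon'=0$ and $\oint|\epsilon'|^2=|\epsilon|^2(1+O(|\epsilon|^2))$. Recalling that $g=W-\|\bS\|_2^2$, we obtain
\begin{equation}\label{eq:response}
  g-\oint g^\epsilon=|\epsilon|^2\big(1+O(|\epsilon|^2)\big)w_i\tilde w_j.
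\end{equation}
We now take expectations in \eqref{eq:U} for both flows and subtract:
\begin{multline}\label{eq:subtract}
  \int_0^S\E\Big[g-\oint g^\epsilon\Big]ds=\E\Big[\oint\mathcal{U}_0^\epsilon-\mathcal{U}_0\Big]-\E\Big[\oint\mathcal{U}_S^\epsilon-\mathcal{U}_S\Big]\\+O(SW^{-1/2}).
\end{multline}

Since $h$ is Lipschitz for the trace norm, \eqref{eq:rank_one} gives $|\mathcal{U}^\epsilon-\mathcal{U}|\le C|\epsilon|\sqrt{w\tilde w}$. So the term at time $S$ is $O(|\epsilon|S^{-2})$ by Corollary \ref{cor:stationary}(iii).

At time zero, \eqref{eq:rank_one} reads $\bS^\epsilon=\bS+\epsilon'\sqrt{T_iT_j}\,\mbf{p}_i\mbf{q}_j^*$. In the singular bases, only the principal block indexed by $\{i,j\}$ changes. The difference $h^\epsilon-h$ is the corresponding difference for this block, times a factor in $[0,1]$ from the other indices. For a contraction of size at most two, $h$ is a rational function whose denominator $\det(1+\mu\bT)$ is at least one. Its derivatives of order at most three are therefore bounded by $C(1+\mu)^C$. Taylor's theorem gives
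\[
  \oint\mathcal{U}_0^\epsilon-\mathcal{U}_0=|\epsilon|^2T_iT_j\langle\cK,h_{ij}\rangle+O(|\epsilon|^3).
\]

We substitute these estimates and \eqref{eq:response} into \eqref{eq:subtract} and divide by $|\epsilon|^2$. The total error is
\[
  O\big(|\epsilon|+|\epsilon|^{-1}S^{-2}+|\epsilon|^{-2}SW^{-1/2}\big)=O(W^{-1/8}).\qedhere
\]
\end{proof}

It remains to sum over $i$ and $j$. Fix $J$, and let $\bP=\bP_--\sum_{i\le J}\bu_i\bu_i^*$. Then $w_\bP=w-\sum_{i\le J}w_i$, and $w_\bP$ starts at $t_J$. Since $w_\bP$ is nonnegative and its jumps are negative, \eqref{eq:dw} and Proposition \ref{prop:apriori} give
\[
  \int_0^S\E[gw_\bP]\,ds\le\E t_J+2\int_0^S\E|\theta\psi_\bP|\,ds=\E t_J+o(1).
\]
The same bound holds with $\tilde w-\sum_{j\le J}\tilde w_j$ in place of $w_\bP$. As $w,\tilde w\le g$, it follows that
\[
  0\le\int_0^S\E\Big[w\tilde w-\sum_{i,j\le J}w_i\tilde w_j\Big]ds\le2\E t_J+o(1).
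\]
On the other side, Lemma \ref{lem:laplacian} gives, at $x=0$,
\[
  0\le\langle\cK,\cL h\rangle-\sum_{i,j\le J}T_iT_j\langle\cK,h_{ij}\rangle\le Cg\,t_J.
\]
The expectation of $g\,t_J$ is at most $(\E g^3\,\E t_J)^{1/2}$, because $t_J\le g$. We let $W\to\infty$ and then $J\to\infty$. By Lemma \ref{lem:rank_one} and Corollary \ref{cor:stationary}(ii),
\[
  \int_0^S\E[w\tilde w]\,ds=\E\langle\cK,\cL h_0\rangle+o(1).
\]
Lemma \ref{lem:flux} and Corollary \ref{cor:stationary}(i) now give $\Gamma_W(z)=\Gamma(a)+o(1)$. Since $a=\st(E)b+o(1)$, this proves Theorem \ref{thm:resolvent}.

\subsection{From the resolvent to the time evolution}\label{sec:time}

The commutator $[\bH,\bP_-]$ involves a single bond, so $\sJ$ has total mass $2W$. If $f$ is a Schwartz function or $f(E)=(E-z)^{-1}$, then
\begin{equation}\label{eq:commutator}
  \E\big\|[\bP_-,f(\bH)]\big\|_2^2=\iint\Big|\frac{f(E)-f(E')}{E-E'}\Big|^2\sJ(dE,dE'),
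\end{equation}
where the quotient is read as $f'(E)$ on the diagonal. This follows from Duhamel's formula in the first case and from the resolvent identity in the second.

We first take $f(E)=(E-z)^{-1}$ with $z=E_0+i\eta$ and $\eta=b/(2W^2)$. The law of $\bH$ is invariant under the reflection $k\mapsto1-k$, so the left-hand side of \eqref{eq:commutator} equals $\Gamma_W(z)/(2\eta^2)$. Thus,
\[
  \frac1{2\eta^2}\int\chi(E_0)^2\Gamma_W(E_0+i\eta)\,dE_0=\Big\|\frac{\chi(E_0)}{(E-z)(E'-z)}\Big\|_{L^2(dE_0\,\sJ)}^2.
\]
Since $\chi$ is Lipschitz, replacing $\chi(E_0)$ by $\chi(E)$ changes the norm by $O(\sqrt{W/\eta})=o(1/\eta)$. We can then integrate out $E_0$ using
\[
  \int\frac{dE_0}{|E-z|^2|E'-z|^2}=\frac{2\pi}{\eta\,[(E-E')^2+4\eta^2]}.
\]
By Theorem \ref{thm:resolvent}, we obtain, for every $b>0$,
\begin{equation}\label{eq:poisson}
  \lim_{W\to\infty}\int\frac{b}{\omega^2+b^2}\,\sj_W(d\omega)=\frac1{2\pi}\int\Gamma(\st(E)b)\chi(E)^2\,dE.
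\end{equation}
The measures $(1+\omega^2)^{-1}\sj_W$ therefore have bounded mass. They are also tight. Indeed,
\[
  \int_{|\omega|>b}\frac{\sj_W(d\omega)}{\omega^2}\le2\int\frac{\sj_W(d\omega)}{\omega^2+b^2},
\]
and the limit of the right-hand side is $O(b^{-1/2})$ by \eqref{eq:expansions}.

Let $(1+\omega^2)^{-1}\sj$ be a subsequential weak limit. Then $\sj$ is even, and $\int b(\omega^2+b^2)^{-1}\sj(d\omega)$ equals the right-hand side of \eqref{eq:poisson}. This equality extends analytically to $\Re b>0$. The real part of its left-hand side is $\pi$ times the Poisson integral of $\sj$, and its right-hand side is continuous up to the imaginary axis. So $\sj$ has the density in Corollary \ref{cor:current}, and the whole sequence converges. The behavior at $\omega=0$ follows from \eqref{eq:expansions}. This proves Corollary \ref{cor:current}.

Next, we take $f(E)=e^{-itE}\chi(E)$ with $t=\tau W^2$. For each $k$, exactly $|k|$ pairs of blocks with difference $k$ are separated by the cut between $0$ and $1$. By translation invariance and unitary invariance, the left-hand side of \eqref{eq:commutator} equals $W\cX_W(t)$. We write
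\[
  f(E)-f(E')=\chi(E)\big(e^{-itE}-e^{-itE'}\big)+\big(\chi(E)-\chi(E')\big)e^{-itE'}.
\]
The second term contributes $O(\sqrt W)$ to the norm in $L^2(\sJ)$. Hence
\[
  \Big(\frac{\cX_W(\tau W^2)}{W}\Big)^{1/2}=\Big(\int\frac{2-2\cos\omega\tau}{\omega^2}\,\sj_W(d\omega)\Big)^{1/2}+O(W^{-1/2}).
\]
By the weak convergence above, the integral converges locally uniformly in $\tau$ to
\[
  n(\tau)=\int\frac{2-2\cos\omega\tau}{\omega^2}\,\sj(d\omega).
\]
Finally, \eqref{eq:poisson} and the relation $\st=2\pi\rho\ell$ give
\[
  b\int_0^\infty e^{-b\tau}n(\tau)\,d\tau=\int\frac{2\,\sj(d\omega)}{\omega^2+b^2}=\int2\ell(E)\,\frac{\Gamma(\st(E)b)}{\st(E)b}\,\chi(E)^2\rho(E)\,dE.
\]
By \eqref{eq:laplace} and the uniqueness of the Laplace transform, $n(\tau)$ is the limit stated in Theorem \ref{thm:time}. This completes the proof.

\end{document}
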